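\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ric}{\operatorname{ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Isom}{\mathsf{Isom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\g}{\mathrm{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A non-collapsing theorem for Einstein manifolds with discrete symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

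\begin{abstract}
We prove that a negative-Einstein manifold of finite volume cannot collapse unless its local covers collapse too. The same holds for its quotients by discrete groups of isometries. No bound on the sectional curvature or on the diameter is assumed. It follows that in each dimension the closed aspherical manifolds with $\ric=-\g$ and bounded diameter have finitely many homotopy types. We also obtain linear bounds of Hurwitz type for isometry groups, and a version in all dimensions of the non-collapsing theorem of Cheeger and Tian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Negative-Einstein manifolds have few symmetries. If such a manifold is closed, its isometry group is finite \cite{Boc46}. If a connected Lie group acts on it properly, isometrically and cocompactly, then it is the product of a homogeneous factor and a compact one, as Martinez Wagner \cite{MW26} showed following work of B\"ohm and Lafuente \cite{BL23,BL25}. This article is about discrete groups $\Gamma\subseteq\Isom(M)$, such as deck groups. They do not force a splitting. The basic question is instead whether $\Gamma$ can imitate a connected group so well that $M/\Gamma$ is collapsed. We show that it cannot, using only Ricci curvature and volume.

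Throughout, $(M,\g)$ is a complete connected Riemannian manifold of dimension $n\geq2$ with
\begin{equation}\label{eq:P}
-(n-1)\,\g\leq\ric_\g\leq-\lambda\,\g,\qquad 0<\lambda\leq n-1. \tag{P}
\end{equation}
Every negative-Einstein manifold satisfies \eqref{eq:P} with $\lambda=1$ after scaling. The group $\Gamma\subseteq\Isom(M)$ is discrete; it may be trivial, and it need not act freely. We write $Q:=M/\Gamma$, denote by $\mu$ the Riemannian measure of $Q$, and set
$$
V(q):=\mu(B(q,1)),\qquad q\in Q.
$$

An \emph{unwinding} of $M$ at $x$ is a local isometry $\pi:(\widetilde U,\tilde x)\to(M,x)$ from a connected, possibly incomplete, Riemannian $n$-manifold in which $B(\tilde x,1)$ is relatively compact. We call $M$ \emph{$v_0$-noncollapsed after unwinding} if every point has an unwinding with $\vol B(\tilde x,1)\geq v_0$. This is the case if all unit balls in some covering space of $M$ have volume at least $v_0$. Up to scaling, it is also the case if $M$ has locally bounded Ricci covering geometry in the sense of Rong; see \cite[Section~3]{HRW20}.

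\begin{maintheorem}\label{thm:A}
Given $n,\lambda$ and $v_0>0$, there are $C,\delta>0$ with the following property. If $M^n$ satisfies \eqref{eq:P} and is $v_0$-noncollapsed after unwinding, and $\mu(Q)<\infty$, then
$$
\mu\{q\in Q: V(q)\leq t\}\leq C\,t^\delta\,\mu(Q)\qquad\text{for all }t>0.
$$
In particular, $\mu(Q)\geq C^{-1/\delta}$.
\end{maintheorem}

The last assertion is the case $t=\mu(Q)$.

For symmetric spaces of non-compact type, the volume bound is the theorem of Kazhdan and Margulis \cite{KM68}, and a power law for the thin part was proved by Gelander, Levit and Margulis \cite{GLM}. For sectional curvature in $[-1,0)$, the volume bound goes back to Margulis, Heintze and Gromov; see \cite{Gro78}. For negative Ricci curvature, the closest earlier result is due to Rong \cite{Ron98}, who assumes bounds on both the sectional curvature and the diameter; see also \cite[Section~7]{Hua19}. Theorem~\ref{thm:A} has neither assumption. In particular, it applies to families of Einstein metrics that develop singularities.

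\subsubsection*{The role of the hypotheses:}
The constant $\lambda$ must be positive: let large cyclic groups act on the round $\mathbb S^3$, or on the product of a closed hyperbolic surface and a circle. The lower Ricci bound prevents one from shrinking a closed hyperbolic manifold. A power of $t$ is the best kind of decay one can hope for, since $\mu\{V\leq t\}$ is comparable to $t$ in a hyperbolic cusp.

We do not know whether the assumption on unwindings can be removed. Theorem~\ref{thm:G} below does not use it, and shows how singular a counterexample would have to be. Our constants come from compactness arguments and are not explicit.

\subsubsection*{Isometry groups:}
If $M$ is closed, then $\Gamma=\Isom(M)$ is finite and $\mu(Q)=\vol(M)/|\Gamma|$. Theorem~\ref{thm:A} thus gives an analogue of Hurwitz's bound for hyperbolic surfaces.

\begin{maincorollary}\label{cor:B}
If $M^n$ is closed, satisfies \eqref{eq:P} and is $v_0$-noncollapsed after unwinding, then
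$$
|\Isom(M)|\leq C(n,\lambda,v_0)\,\vol(M).
$$
\end{maincorollary}

Dai, Shen and Wei \cite{DSW94} bounded the order of $\Isom(M)$ in terms of the dimension, the Ricci bounds, the volume and the injectivity radius.

\subsubsection*{Aspherical manifolds:}
By a theorem of Guth \cite{Gut11}, the universal cover of any closed aspherical Riemannian $n$-manifold contains a unit ball of volume at least $c(n)>0$. If \eqref{eq:P} holds and $\operatorname{diam}M\leq d$, volume comparison then bounds the volume of every unit ball in the universal cover from below by some $v_0(n,d)>0$. So Theorem~\ref{thm:A} applies.

\begin{maincorollary}\label{cor:C}
Closed aspherical $n$-manifolds satisfying \eqref{eq:P} and $\operatorname{diam}M\leq d$ have volume at least $c(n,\lambda,d)>0$ and at most $C(n,\lambda,d)$ isometries. They fall into finitely many homotopy types.
\end{maincorollary}

For the last assertion, recall that closed $n$-manifolds with a lower Ricci bound, a lower volume bound and an upper diameter bound have only finitely many fundamental groups \cite{And90}. The sign of the Ricci curvature matters here, since the circle bundles over a fixed hyperbolic surface all carry metrics with uniformly bounded curvature and diameter.

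\subsubsection*{Integral curvature bounds:}
For Einstein metrics, the assumption on unwindings can be traded for a bound on the mean of $|\Rm|^{n/2}$.

\begin{maintheorem}\label{thm:D}
Given $n\geq3$ and $\Lambda,\eta>0$, there is $t>0$ with the following property. If $\ric_\g=-\g$, $\mu(Q)<\infty$ and $\int_Q|\Rm|^{n/2}d\mu\leq\Lambda\,\mu(Q)$, then
$$
\mu\{V\leq t\}\leq\eta\,\mu(Q).
$$
In particular, $\mu(Q)\geq c(n,\Lambda)>0$.
\end{maintheorem}

For $n=4$ and trivial $\Gamma$, non-collapsing was proved by Cheeger and Tian \cite{CT06}, by an argument that relies on the Chern--Gauss--Bonnet formula. Allowing nontrivial $\Gamma$ gives the following purely topological bound.

\begin{maincorollary}\label{cor:E}
There is an absolute constant $C$ with the following property. Let $M$ be a closed four-manifold which is aspherical or diffeomorphic to a complex surface of general type. Then every negative-Einstein metric on $M$ satisfies $|\Isom(M)|\leq C\,\chi(M)$.
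\end{maincorollary}

This should be compared with Xiao's bound $42^2c_1^2$ for the number of automorphisms of a minimal surface of general type \cite{Xia}. The metrics in Corollary~\ref{cor:E} need not be K\"ahler.

\subsubsection*{Degenerations:}
In the situations above, no volume disappears into the collapsed part in a limit.

\begin{maincorollary}\label{cor:F}
Let $M_i$ be a sequence of $n$-manifolds of bounded volume which satisfy the hypotheses of Theorem~\ref{thm:A}, or of Theorem~\ref{thm:D}, with trivial $\Gamma$ and fixed constants. After passing to a subsequence, there are at most countably many mutually diverging sequences of base points whose pointed Gromov--Hausdorff limits $Y_l$ are noncollapsed and satisfy
$$
\sum_l\mathcal H^n(Y_l)=\lim_{i\to\infty}\vol(M_i).
$$
\end{maincorollary}

\subsection{Outline of the proof of Theorem A}

Let $\rho(x)\in(0,1]$ be the harmonic radius of $M$ at $x$, computed with charts that need not be injective (Definition~\ref{def:chart}). The mechanism behind our results is visible in the following estimate, which assumes only \eqref{eq:P} and finite volume.

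\begin{maintheorem}\label{thm:G}
Given $n,\lambda$ and $r\in(0,1)$, there are $C',\delta>0$ such that, if \eqref{eq:P} holds and $\mu(Q)<\infty$, then
$$
\mu\{V\leq t\}\leq C'\,t^\delta\mu(Q)+\frac{C(n)}{\lambda r^2}\,\mu\{\rho\leq r\}\qquad\text{for all }t>0.
$$
\end{maintheorem}

Along a collapsing sequence, the set $\{\rho\leq r\}$ must therefore occupy a proportion at least $c(n)\lambda r^2$ of the volume in the limit. In this sense collapse requires singularities of codimension at most two. By the work of Cheeger and Naber \cite{CN15}, the singularities of noncollapsed unwindings have codimension four. Theorem~\ref{thm:A} follows from a localized form of this comparison.

The main step is a linear isoperimetric inequality on the region where $V$ is small and $\rho>r$, with a constant of order $\lambda r^2$ (Theorem~\ref{thm:iso}). It starts from a known form of Bochner's identity: the volume density $v$ of the orbits of an abelian algebra of Killing fields satisfies
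\begin{equation}\label{eq:bochner}
\Delta\log v\geq\lambda.
\end{equation}
This was used in \cite{Ron98,NT18}, and its nilpotent generalization underlies \cite{BL23,MW26}. If $\nabla\log v$ were a globally defined bounded vector field, the divergence theorem would finish the proof. Three difficulties stand in the way. The small local symmetries are discrete and need not commute. Their rank changes from place to place. Finally, they may have fixed points, where $\nabla\log v$ blows up.

In each chart we keep only the symmetries whose size is at most $R$ times that of the smallest one. After rescaling, they converge to commuting Killing fields, so the weighted densities of \cite{BL23} are not needed. Overlapping charts produce the same fields if $R$ lies in a gap of the spectrum of sizes. No single $R$ works for all charts, but a pigeonhole argument gives one that works outside a small proportion of the volume. Fixed points are controlled by the weak Harnack inequality. We then add up the local inequalities \eqref{eq:bochner} with a partition of unity on the disjoint union of the charts.

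Several of these devices have a history. The commutation of smallest elements is Zassenhaus's argument, and the selection of a gap in a length spectrum appears in \cite{CG90}. Non-injective harmonic charts come from \cite{PWY99}, and integration over a union of charts is modeled on the use of groupoids in \cite{Lot10}.

\subsection{Organization of the article}

Section~\ref{sec:actions} contains preliminaries on orbit spaces and charts. Section~\ref{sec:transitions} studies the local isometries between charts, and Section~\ref{sec:killing} studies commuting Killing fields. The two are combined in Section~\ref{sec:stable}. The isoperimetric inequality is proved in Section~\ref{sec:iso}, and the main results are deduced in Section~\ref{sec:proofs}.

From now on, $c$ and $C$ denote positive constants that depend only on $n$, unless other dependencies are displayed.

\section{Discrete isometric actions}\label{sec:actions}

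\subsection{The orbit space}

The action of $\Gamma$ is proper, and it is free outside a null set. We identify $\Gamma$-invariant sets and functions on $M$ with sets and functions on $Q$. Integration against $\mu$ is then integration over a measurable fundamental domain.

If $x\in M$ projects to $q$, then $\mu(B(q,r))=\vol(F_x\cap B(x,r))/|\Gamma_x|$, where $F_x$ is the Dirichlet domain of $x$. Since $F_x$ is star-shaped about $x$, the Bishop--Gromov inequality holds on $Q$. In particular there is $A=A(n)>1$ such that
\begin{equation}\label{eq:A}
V(q')\leq A\,V(q)\qquad\text{if }d(q,q')\leq1.
\end{equation}
Moreover, if $r\leq1$ and $\{q_a\}$ is $r$-separated, then no point lies in more than $C$ of the balls $B(q_a,7r)$.

Let $\pi:\widetilde U\to M$ be a local isometry, let $B(\tilde x,R)\subseteq\widetilde U$ be relatively compact, and let $q\in Q$ be the image of $\tilde x$. A \emph{sheet} over $y\in M$ is a pair $(\gamma,z)\in\Gamma\times\widetilde U$ with $\gamma\pi(z)=y$. Let $\mathcal N(y,r)$ be the number of sheets over $y$ with $z\in B(\tilde x,r)$. This function is $\Gamma$-invariant and vanishes outside $B(q,r)$.

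\begin{lemma}\label{lem:count}
For every nonnegative or integrable function $f$ on $\widetilde U$,
\begin{equation}\label{eq:unfold}
\int_Q\ \sum_{(\gamma,z)\text{ over }y}f(z)\,d\mu(y)=\int_{\widetilde U}f.
\end{equation}
If $3r\leq R$ and $y\in B(q,r)$, then
\begin{equation}\label{eq:count}
\mathcal N(y,r)\leq\frac{\vol B(\tilde x,3r)}{\mu(B(q,r))},\qquad
\mathcal N(y,3r)\geq\frac{\vol B(\tilde x,r)}{\mu(B(q,r))}.
\end{equation}
\end{lemma}

\begin{proof}
Summing over $\gamma$ turns the integral over a fundamental domain into an integral over $M$. So \eqref{eq:unfold} is the area formula for $\pi$.

Two points of $B(q,r)$ have representatives $y,y'\in M$ joined by a curve $\ell$ of length less than $2r$. Given a sheet $(\gamma,z)$ over $y$ with $z\in B(\tilde x,r)$, lift $\gamma^{-1}\ell$ through $\pi$, starting at $z$. The lift exists because it stays in $B(\tilde x,3r)$. Its endpoint $z'$ gives a sheet $(\gamma,z')$ over $y'$, and this assignment is injective by uniqueness of lifts. Hence $\mathcal N(y,r)\leq\mathcal N(y',3r)$. Integrating in $y'$, or in $y$, and using \eqref{eq:unfold} gives \eqref{eq:count}.
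\end{proof}

\subsection{Harmonic charts}

Let $B_r\subseteq\mathbb R^n$ be the Euclidean ball of radius $r$ about the origin.

\begin{definition}\label{def:chart}
A \emph{chart of size $r$} centered at $x\in M$ is a smooth immersion $\varphi:B_r\to M$ with $\varphi(0)=x$, such that the coordinate functions are harmonic for $g:=\varphi^*\g$ and
$$
\sup|g-g_{\mathrm{eucl}}|+r\sup|\partial g|\leq10^{-3}.
$$
Here tensors are measured in the Euclidean norm. We let $\rho(x)$ be the supremum of the sizes $r\leq1$ of charts centered at $x$.
\end{definition}

The function $\rho$ is $\Gamma$-invariant. A chart restricts to a chart on any smaller ball in its domain. Therefore $\rho$ is lower semicontinuous, and
\begin{equation}\label{eq:rho}
\rho(x)>r,\quad d(x,y)<r/4\qquad\Longrightarrow\qquad\rho(y)>r/2.
\end{equation}

Requiring $\varphi$ to be injective gives the usual harmonic radius $r_h$. We will use the following case of the codimension four theorem. Its proof is local, so completeness is not required.

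\begin{theorem}[{\cite[Theorem~1.8 and Remark~1.11]{CN15}}]\label{thm:CN}
Let $B(\tilde x,1)$ be a relatively compact ball in a Riemannian $n$-manifold with $|\ric|\leq n-1$, and assume $\vol B(\tilde x,1)\geq v_0$. Then
$$
\vol\{z\in B(\tilde x,1/2):r_h(z)\leq r\}\leq C(n,v_0)\,r^3\qquad\text{for all }r>0.
$$
\end{theorem}

\section{Transitions between charts}\label{sec:transitions}

In Sections~\ref{sec:transitions}--\ref{sec:iso}, \emph{all charts have size $100$}. In harmonic coordinates we have $g^{kl}\partial_k\partial_lg_{ij}=-2\ric_{ij}+O(|\partial g|^2)$. Elliptic regularity and Morrey's inequality give
\begin{equation}\label{eq:reg}
\|g\|_{W^{2,2n}(B_{90})}+\|g\|_{C^{1,1/2}(B_{90})}\leq C.
\end{equation}

\begin{definition}
A \emph{transition} from a chart $\varphi$ to a chart $\varphi'$ is a smooth map $\tau:B_{40}\to B_{60}$ such that $\varphi'\circ\tau=\gamma\circ\varphi$ for some $\gamma\in\Gamma$. A transition from $\varphi$ to itself is a \emph{symmetry} of $\varphi$.
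\end{definition}

A transition is a local isometry. It determines $\gamma$, and it is determined by $\gamma$ and its value at one point. By properness there are only finitely many transitions between two given charts.

If $z,z'\in B_6$ and $\gamma\varphi(z)=\varphi'(z')$, then there is a transition associated with $\gamma$ such that $\tau(z)=z'$. Indeed, let $\tau(x)$ be the endpoint of the lift through $\varphi'$, starting at $z'$, of the image under $\gamma\varphi$ of the segment from $z$ to $x$. This lift stays in $B_{53}$. Consequently, the germ of a composition of transitions and their local inverses extends to a transition whenever it sends a point of $B_6$ into $B_6$. Products and inverses are understood in this sense.

If $\Xi$ and $\Xi'$ are the Christoffel symbols of the two charts, then
\begin{equation}\label{eq:isom}
\partial_i\partial_j\tau^k=\Xi^l_{ij}\,\partial_l\tau^k-(\Xi'^{\,k}_{lm}\circ\tau)\,\partial_i\tau^l\,\partial_j\tau^m .
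\end{equation}
Hence $\|\tau\|_{C^{2,1/2}(B_{40})}\leq C$. The singular values of $d\tau$ lie in $[0.99,1.01]$. So $\tau$ is injective on sets of diameter $c$, and for $z\in B_6$ it has a $C^2$-bounded local inverse on a ball of radius $c$ about $\tau(z)$.

For a vector field $X$, let
$$
J_zX:=(X(z),dX_z)\in\mathbb R^N,\qquad N:=n+n^2,
$$
be its $1$-jet at $z$, and write $J:=J_0$. For a symmetry $\sigma$ of $\varphi$, set
$$
X_\sigma:=\sigma-\id,\qquad\|\sigma\|:=|JX_\sigma|.
$$

\begin{lemma}\label{lem:harnack}
Every symmetry satisfies $\|X_\sigma\|_{C^{2,1/2}(B_{30})}\leq C\,|J_zX_\sigma|$ for all $z\in B_{30}$.
\end{lemma}

\begin{proof}
Write $X=X_\sigma$. By \eqref{eq:isom}, $|\partial^2X|\leq C|\Xi\circ\sigma-\Xi|+C|dX|$. Extend $\Xi|_{B_{60}}$ to a function of bounded norm in $W^{1,2n}(\mathbb R^n)$. The pointwise inequality for Sobolev functions (see \cite{Haj96}) gives
$$
|\Xi(x)-\Xi(y)|\leq|x-y|\,(f_0(x)+f_0(y)),\qquad\|f_0\|_{L^{2n}}\leq C,
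$$
where $f_0$ is a multiple of the maximal function of $|\partial\Xi|$. Since $\sigma$ has bounded multiplicity and Jacobian bounded below, $\|f_0\circ\sigma\|_{L^{2n}(B_{40})}\leq C$. Thus
$$
|\partial^2X(z)|\leq f(z)\,|J_zX|,\qquad\|f\|_{L^{2n}(B_{40})}\leq C.
$$
By Morrey's inequality, the oscillation of $z\mapsto J_zX$ on a ball $B\subseteq B_{40}$ of radius $r\leq1$ is at most $Cr^{1/2}\sup_B|J_zX|$. For a suitable $r=r(n)$ this gives $\sup_B|J_zX|\leq2\inf_B|J_zX|$. Chaining such balls, we get $\sup_{B_{39}}|J_zX|\leq C\inf_{B_{39}}|J_zX|$.

Finally, $\sigma$ is a local isometry and the coordinates are harmonic, so $g^{ij}\partial_i\partial_jX=0$. The Schauder estimates complete the proof.
\end{proof}

In particular, $\|\sigma\|>0$ unless $\sigma=\id$. Define
$$
s(\varphi):=\min\{\|\sigma\|:\sigma\neq\id\text{ is a symmetry of }\varphi\}\in(0,\infty],
$$
with $s(\varphi)=\infty$ if there is no such $\sigma$.

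\begin{lemma}\label{lem:small}
If $\varphi(0)$ projects to $q\in Q$ and $V(q)\leq c$, then $s(\varphi)\leq C\,V(q)^{1/N}$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:count} to $\pi=\varphi$ with $r=1$. There are at least $c/V(q)$ pairs $(\gamma,z)$ with $z\in B_4$ and $\gamma\varphi(z)=\varphi(0)$. They give distinct symmetries $\sigma$, with $\sigma(0)=z$, whose jets $JX_\sigma$ lie in a fixed bounded subset of $\mathbb R^N$. So two of them satisfy $|JX_{\sigma_1}-JX_{\sigma_2}|\leq CV(q)^{1/N}$. Then $\sigma_1^{-1}\sigma_2$ is defined near $0$ and is not the identity. The $C^2$ bound on $\sigma_1^{-1}$ gives $\|\sigma_1^{-1}\sigma_2\|\leq CV(q)^{1/N}$.
\end{proof}

\begin{lemma}\label{lem:conj}
There is $C_0=C_0(n)\geq2$ with the following property. Let $\tau$ be a transition from $\varphi$ to $\varphi'$, and suppose that $z$ and $\tau(z)$ lie in $B_5$. For every symmetry $\sigma$ of $\varphi$ with $\|\sigma\|\leq c$, there is a symmetry $\sigma'$ of $\varphi'$ with $\|\sigma'\|\leq C_0\|\sigma\|$ and
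\begin{equation}\label{eq:conj}
X_{\sigma'}\circ\tau=\tau\circ\sigma-\tau\qquad\text{on }z+B_1.
\end{equation}
If $s(\varphi),s(\varphi')\leq c$, then $C_0^{-1}\leq s(\varphi')/s(\varphi)\leq C_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:harnack}, the germ of $\tau\sigma\tau^{-1}$ at $\tau(z)$ is defined and sends $\tau(z)$ into $B_6$. Let $\sigma'$ be its extension. On $z+B_1$, the maps $\sigma'\circ\tau$ and $\tau\circ\sigma$ are lifts of the same map, and they agree at $z$. This proves \eqref{eq:conj}.

From \eqref{eq:conj}, its derivative and the $C^2$ bound on $\tau$, we obtain $|J_{\tau(z)}X_{\sigma'}|\leq C|J_zX_\sigma|$. Lemma~\ref{lem:harnack} turns this into $\|\sigma'\|\leq C_0\|\sigma\|$. If $\sigma\neq\id$, then $\sigma'\neq\id$, so $s(\varphi')\leq C_0s(\varphi)$. The reverse inequality follows by using $\tau^{-1}$.
\end{proof}

\section{Commuting Killing fields}\label{sec:killing}

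Here we study the objects that will arise as limits of charts. Fix $C_1=C_1(n)$ larger than the constants in \eqref{eq:reg} and Lemma~\ref{lem:harnack}.

\begin{definition}
A \emph{model} is a pair $(g,\fa)$. Here $g$ is a metric on $B_{30}$ with $|g-g_{\mathrm{eucl}}|\leq10^{-3}$ and $\|g\|_{W^{2,2n}}\leq C_1$, and $\fa$ is a nonzero vector space of commuting Killing fields of $g$ such that
\begin{equation}\label{eq:model}
\|X\|_{C^{2,1/2}(B_{30})}\leq C_1|J_zX|\qquad\text{for all }X\in\fa,\ z\in B_{30}.
\end{equation}
The \emph{density} of the model is
\begin{equation}\label{eq:v}
v:=|Y_1\wedge\dots\wedge Y_k|_g,
\end{equation}
where $Y_1,\dots,Y_k$ is a basis of $\fa$ whose jets $JY_j$ are orthonormal in $\mathbb R^N$.
\end{definition}

The map $J$ is injective on $\fa$ by \eqref{eq:model}, so such a basis exists. Any other basis of $\fa$ changes \eqref{eq:v} by a positive constant factor, and this factor is $1$ if its jets are orthonormal too.

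\begin{lemma}\label{lem:nondeg}
Every model satisfies $\sup_{B_{30}}v\leq C$ and $\sup_{B_1}v\geq c$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:model}. Any sequence of models has a subsequence converging to a model, with the metrics converging in $C^1$ and the bases $Y_j$ in $C^2$. It therefore suffices to show that $v$ does not vanish identically on $B_1$.

Suppose it does. Choose $z\in B_1$ at which $W:=\{Y(z):Y\in\fa\}$ has maximal dimension, and fields $X_1,\dots,X_l\in\fa$ whose values at $z$ form a basis of $W$. Since $l<\dim\fa$, there is a nonzero $X\in\fa$ with $X(z)=0$. By maximality, $X=\sum f_jX_j$ near $z$, with $C^1$ functions $f_j$ vanishing at $z$. Hence $(\nabla X)_z$ takes values in $W$. It also vanishes on $W$, because $\nabla_YX=\nabla_XY=0$ at $z$ for all $Y\in\fa$. A skew-symmetric endomorphism with these two properties is zero. Thus $J_zX=0$, contradicting \eqref{eq:model}.
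\end{proof}

The next identity is well known for smooth metrics; compare \cite{Ron98,NT18,BL23}.

\begin{lemma}\label{lem:bochner}
If a model satisfies $\ric_g\leq-\lambda g$ almost everywhere, then $\Delta\log v\geq\lambda$ almost everywhere on $\{v>0\}$.
\end{lemma}

\begin{proof}
For $X,Y\in\fa$ we have $\nabla X\in W^{1,2n}$ and $\ip XY\in W^{2,2n}$. The Ricci identity therefore holds almost everywhere, and it gives as usual
$$
\Delta\ip XY=2\ip{\nabla X}{\nabla Y}-2\ric(X,Y).
$$
Fix a point with $v>0$ at which this holds for all $X,Y\in\fa$. Choose a basis $X_1,\dots,X_k$ of $\fa$ that is $g$-orthonormal there, and put $h_{ab}=\ip{X_a}{X_b}$ and $S_a=\nabla X_a$. The endomorphisms $S_a$ are skew-symmetric, and $S_aX_b=S_bX_a$ because the fields commute. Thus $\nabla h_{ab}=-2S_aX_b$. Since $\log v-\frac12\log\det h$ is constant, at our point we get
$$
\Delta\log v=\frac12\sum_a\Delta h_{aa}-\frac12\sum_{a,b}|\nabla h_{ab}|^2
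=\sum_a\Big(|S_a|^2-2\sum_b|S_aX_b|^2-\ric(X_a,X_a)\Big).
$$
The quantity $\ip{S_aX_b}{X_c}$ is symmetric in $(a,b)$ and skew in $(b,c)$, so it vanishes. Hence $S_a$ maps the span of the $X_b$ into its orthogonal complement. Skew-symmetry then gives $|S_a|^2\geq2\sum_b|S_aX_b|^2$, and so $\Delta\log v\geq k\lambda$.
\end{proof}

Fix a smooth nondecreasing function $\xi:[0,\infty)\to[0,1]$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For $0<\eta\leq1/4$, set
\begin{equation}\label{eq:Z}
Z:=\xi(v/\eta)\,\nabla\log v,
\end{equation}
with $Z=0$ where $v\leq\eta$.

\begin{prop}\label{prop:model}
There is $p=p(n)>1$ such that every model with $\ric_g\leq-\lambda g$ satisfies
$$
\operatorname{div}Z\geq\lambda\,\xi(v/\eta),\qquad
\vol(B_6\cap\{v\leq\eta\})\leq\frac{C}{|\log2\eta|},\qquad
\int_{B_5}|Z|^p\leq C.
$$
The constants do not depend on $\eta$ or $\lambda$.
\end{prop}

\begin{proof}
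The field $Z$ is of class $W^{1,2n}$, and the first inequality follows from Lemma~\ref{lem:bochner} and $\xi'\geq0$.

Define $F$ by $F'(t)=\xi(t/\eta)/t$ and $F(t)=\log t$ for $t\geq2\eta$. Then $Z=\nabla F(v)$ and
$$
\log v\leq F(v)\leq\max\{\log v,\log2\eta\}.
$$
By Lemma~\ref{lem:nondeg}, there is $C_2=C_2(n)>0$ such that $w:=C_2-F(v)$ satisfies $w\geq1$ and $\inf_{B_1}w\leq C$. Moreover, $w$ is superharmonic. Put $\iota=1/(2n)$. The weak Harnack inequality \cite[Theorem~8.18]{GT01} gives
$$
\int_{B_6}w^{1+2\iota}\leq C.
$$
Since $w\geq|\log2\eta|$ on $\{v\leq\eta\}$, the second inequality follows.

Let $\zeta$ be a cutoff function supported in $B_6$ and equal to $1$ on $B_5$. Testing $\Delta w\leq0$ against $\zeta^2w^{-\iota}$ gives
$$
\int_{B_5}w^{-1-\iota}|\nabla w|^2\leq4\iota^{-2}\int w^{1-\iota}|\nabla\zeta|^2\leq C.
$$
Choose $p\in(1,2)$ with $(1+\iota)p/(2-p)\leq1+2\iota$. By H\"older's inequality,
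\[
\int_{B_5}|\nabla w|^p\leq\Big(\int_{B_5}w^{-1-\iota}|\nabla w|^2\Big)^{p/2}\Big(\int_{B_5}w^{(1+\iota)p/(2-p)}\Big)^{1-p/2}\leq C.\qedhere
\]
\end{proof}

\section{Stable charts}\label{sec:stable}

\subsection{The smallest symmetries of a chart}

Consider a discrete subgroup of $\mathbb R^N$ whose nonzero vectors have length at least $1$. The balls of radius $1/2$ about its points are disjoint. So any $k$ linearly independent vectors in it span a parallelepiped of volume at least that of a $k$-dimensional ball of radius $1/2$. Fix $\kappa=\kappa(n)\in(0,1)$ such that this lower bound exceeds $\kappa$ for all $1\leq k\leq N$. Set $D:=C_0^2$.

\begin{definition}\label{def:stable}
Let $\varphi$ be a chart with $s=s(\varphi)<\infty$, and let $R\geq1$. We denote by $k(\varphi,R)$ the largest $k$ for which there are symmetries $\sigma_1,\dots,\sigma_k$ with
\begin{equation}\label{eq:gen}
\|\sigma_j\|\leq Rs,\qquad|JX_{\sigma_1}\wedge\dots\wedge JX_{\sigma_k}|\geq\kappa s^k.
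\end{equation}
The chart is \emph{$R$-stable} if $k(\varphi,DR)=k(\varphi,R)$.
\end{definition}

The function $k(\varphi,\cdot)$ is nondecreasing with values in $\{1,\dots,N\}$. This proves the following.

\begin{lemma}\label{lem:pigeon}
A chart with $s(\varphi)<\infty$ is $D^j$-stable for all but at most $N-1$ integers $j\geq0$.
\end{lemma}

For each $R$-stable chart, fix symmetries as in \eqref{eq:gen} with $k=k(\varphi,R)$, and let $\fa_\varphi$ be the span of the fields $X_{\sigma_j}$. Define $v_\varphi$ and $Z_\varphi$ by \eqref{eq:v} and \eqref{eq:Z}, using $\fa_\varphi$ and the metric of the chart. The \emph{exceptional set} of $\varphi$ is
$$
E_\varphi:=B_5\cap\{v_\varphi\leq3\eta\}.
$$

\begin{prop}\label{prop:limit}
Fix $n,\lambda,R,\eta$. Let $\varphi_i$ be $R$-stable charts for pairs $(M_i,\Gamma_i)$ satisfying \eqref{eq:P}, and assume that $s_i:=s(\varphi_i)\to0$. After passing to a subsequence, there is a model $(g,\fa)$ with $\ric_g\leq-\lambda g$ almost everywhere, such that on $\overline B_{30}$:
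\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $g_i\to g$ in $C^1$, and the fields $X_{\sigma_{j,i}}/s_i$ associated with the chosen symmetries converge in $C^2$ to a basis of $\fa$;
\item $v_{\varphi_i}\to v$ and $Z_{\varphi_i}\to Z$ uniformly;
\item if $\sigma_i$ are symmetries of $\varphi_i$ with $\|\sigma_i\|\leq DRs_i$, then every subsequential $C^2$ limit of $X_{\sigma_i}/s_i$ lies in $\fa$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:reg}, we may assume that $g_i\to g$ in $C^1$ and weakly in $W^{2,2n}$. The Ricci tensors then converge weakly in $L^{2n}$, so $\ric_g\leq-\lambda g$ almost everywhere.

Let $L_i\subseteq C^2(\overline B_{30},\mathbb R^n)$ be the set of all fields $X_\sigma/s_i$, where $\sigma$ is a symmetry of $\varphi_i$. The ambient space is separable. After passing to a subsequence, the sets $L_i$ therefore have a Kuratowski limit $L$. This means that every element of $L$ is a limit of elements of the $L_i$, and that every subsequential limit of such elements lies in $L$. By Lemma~\ref{lem:harnack}, a sequence $X_{\sigma_i}/s_i$ with $\|\sigma_i\|=O(s_i)$ is precompact, and all elements of $L$ satisfy \eqref{eq:model}. By the definition of $s_i$, nonzero elements of $L$ have $|JX|\geq1$.

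Suppose that $X_{\sigma_i}/s_i\to X$ and $X_{\sigma_i'}/s_i\to X'$. Dividing $\sigma_i^*g_i-g_i=0$ by $s_i$ and passing to the limit shows that $X$ is a Killing field of $g$. For large $i$, the symmetries $\sigma_i\sigma_i'$ and $\sigma_i^{-1}$ are defined, and
$$
X_{\sigma_i\sigma_i'}=X_{\sigma_i}\circ\sigma_i'+X_{\sigma_i'},\qquad X_{\sigma_i^{-1}}\circ\sigma_i=-X_{\sigma_i}.
$$
Their norms are therefore $O(s_i)$, and their rescaled fields converge to $X+X'$ and $-X$. Thus $L$ is a group under addition.

It also follows that the rescaled field of the commutator of $\sigma_i$ and $\sigma_i'$ tends to zero. By the minimality of $s_i$, this commutator is the identity for large $i$. Equivalently,
$$
X_{\sigma_i}\circ\sigma_i'-X_{\sigma_i}=X_{\sigma_i'}\circ\sigma_i-X_{\sigma_i'}.
$$
Dividing by $s_i^2$ gives $dX(X')=dX'(X)$ in the limit. So the elements of $L$ commute as vector fields.

The map $J$ sends $L$ isomorphically onto a discrete subgroup of $\mathbb R^N$. Hence $L$ has a basis whose jets are linearly independent over $\mathbb R$. Inequality \eqref{eq:model} passes to rational combinations of this basis by homogeneity, and to real combinations by continuity.

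Passing to a further subsequence, assume that $k=k(\varphi_i,R)$ is constant and that $X_{\sigma_{j,i}}/s_i\to X_j\in L$ for $1\leq j\leq k$. The jets $JX_j$ are independent by \eqref{eq:gen}. Their fields span a space $\fa$ such that $(g,\fa)$ is a model, and (i) holds. The Gram--Schmidt process shows that $v_{\varphi_i}^2\to v^2$ in $C^1$, which gives (ii).

Finally, suppose that a limit $X$ as in (iii) does not lie in $\fa$. Then $JX_1,\dots,JX_k,JX$ are independent vectors of $JL$, so their wedge product has norm greater than $\kappa$. Thus $k(\varphi_i,DR)\geq k+1$ for infinitely many $i$, contradicting stability.
\end{proof}

\subsection{The local vector fields}

The fields $Z_\varphi$ satisfy Bochner's inequality up to a small error, and they nearly agree on overlaps. Integrals over a chart are taken with respect to its metric.

\begin{prop}\label{prop:local}
Given $n,\lambda$, $\theta\in(0,1)$ and $R\geq1$, there are $\eta,s_0>0$ such that the following statements hold for all $R$-stable charts $\varphi,\varphi'$ with $s(\varphi),s(\varphi')\leq s_0$.
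\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\int_{B_5}|Z_\varphi|^p\leq C$ and $\vol(E_\varphi)\leq\theta$.
\item If $\beta\geq0$ is $1$-Lipschitz on $\overline B_5$ for the Euclidean metric and vanishes on $\partial B_5$, then
$$
-\int_{B_5}\ip{Z_\varphi}{\nabla\beta}\geq\lambda\int_{B_5}\beta-\theta.
$$
\item If $\tau$ is a transition from $\varphi$ to $\varphi'$, $z\in B_5\setminus E_\varphi$ and $\tau(z)\in B_5\setminus E_{\varphi'}$, then
$$
|d\tau_z(Z_\varphi(z))-Z_{\varphi'}(\tau(z))|\leq\theta.
$$
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:model}, we can choose $\eta\leq1/16$ such that every model with $\ric_g\leq-\lambda g$ has
$$
\vol(B_6\cap\{v\leq4\eta\})\leq\frac{\theta}{10n}.
$$
A function $\beta$ as in (ii) is bounded by $5$, and $\lambda\leq n$. Hence every such model satisfies
$$
-\int\ip Z{\nabla\beta}\geq\lambda\int\xi(v/\eta)\beta\geq\lambda\int\beta-\frac\theta2.
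$$

Suppose that (i) or (ii) fails along a sequence with $s(\varphi_i)\to0$, where the constant in (i) is that of Proposition~\ref{prop:model} plus one. Pass to a limit model by Proposition~\ref{prop:limit}. The metrics and the fields $Z_{\varphi_i}$ converge uniformly, and $E_{\varphi_i}\subseteq\{v\leq4\eta\}$ for large $i$. So (i) and (ii) hold for large $i$, uniformly in $\beta$. This is a contradiction.

Now suppose that (iii) fails for data $\varphi_i,\varphi_i',\tau_i,z_i$ with $s_i=s(\varphi_i)\to0$ and $s_i'=s(\varphi_i')\to0$. Pass to limit models $(g,\fa)$ and $(g',\fa')$. We may also assume that $z_i\to z$, that $\tau_i\to\tau$ in $C^2$, and, by Lemma~\ref{lem:conj}, that $s_i'/s_i\to\omega\in[C_0^{-1},C_0]$. Near $z$, the map $\tau$ is an isometry from $g$ to $g'$.

Apply Lemma~\ref{lem:conj} to the chosen symmetries $\sigma_{j,i}$ of $\varphi_i$. The resulting symmetries of $\varphi_i'$ satisfy
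$$
\|\sigma_{j,i}'\|\leq C_0Rs_i\leq DRs_i'.
$$
By Proposition~\ref{prop:limit}\,(iii), along a subsequence $X_{\sigma'_{j,i}}/s_i'$ converges to some $X_j'\in\fa'$. Dividing \eqref{eq:conj} by $s_i$ and passing to the limit, we obtain
$$
\omega\,X_j'\circ\tau=d\tau(X_j)\qquad\text{near }z,
$$
where $X_j$ is the limit basis of $\fa$. Elements of a model are determined by their germs, so $\tau$ induces an injection $\fa\to\fa'$. Exchanging the two sequences of charts shows that $\dim\fa=\dim\fa'$.

Therefore $v'\circ\tau$ is a positive constant multiple of $v$ near $z$. Since $v(z)\geq3\eta$ and $v'(\tau(z))\geq3\eta$, both cutoffs equal $1$ at these points. We conclude that $d\tau_z(Z(z))=Z'(\tau(z))$. By Proposition~\ref{prop:limit}\,(ii), this contradicts the failure of (iii).
\end{proof}

\section{An isoperimetric inequality for the collapsed part}\label{sec:iso}

For $\Omega\subseteq Q$, let $\partial_r\Omega$ be the set of points at distance less than $r$ from both $\Omega$ and $Q\setminus\Omega$.

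\begin{theorem}\label{thm:iso}
Given $n$ and $\lambda$, there is $\varepsilon>0$ with the following property. Assume \eqref{eq:P} and $\mu(Q)<\infty$. Let $\Omega\subseteq\{V\leq\varepsilon\}$ be a measurable set, each of whose points is the image of the center of a chart of size $100$. Then
$$
\lambda\,\mu(\Omega)\leq C(n)\,\mu(\partial_7\Omega).
$$
\end{theorem}

It is essential for the applications that $C(n)$ does not depend on $\lambda$.

\begin{proof}
Let $\theta\in(0,1/2)$ be a constant depending on $n$ and $\lambda$, to be fixed at the end, and put $T:=\lceil N/\theta\rceil$. By Lemma~\ref{lem:small}, we can choose $\varepsilon$ so that every chart centered over $\Omega$ has $s(\varphi)\leq s_0$, for each of the constants $s_0$ that Proposition~\ref{prop:local} assigns to $R=1,D,\dots,D^{T-1}$.

\medskip\noindent\emph{(i) The choice of $R$.}
Take a maximal $1$-separated set $\{q_a\}\subseteq\Omega$ and charts $\varphi_a$ centered over the points $q_a$. Set $m_a:=V(q_a)$ and $m:=\sum_am_a$. The balls $B(q_a,1)$ cover $\Omega$ with bounded overlap, so
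$$
\mu(\Omega)\leq m\leq C\mu(Q)<\infty.
$$
By Lemma~\ref{lem:pigeon} and averaging over $j$, there is $R=D^j$ with $0\leq j<T$ such that
\begin{equation}\label{eq:unstable}
\sum_{\varphi_a\text{ not }R\text{-stable}}m_a\leq\frac NT\,m\leq\theta m.
\end{equation}
Fix this $R$ and the corresponding $\eta$. If $\varphi_a$ is $R$-stable, put $Z_a:=Z_{\varphi_a}$ and $E_a:=E_{\varphi_a}$. Otherwise put $Z_a:=0$ and $E_a:=B_5$. By Proposition~\ref{prop:local}\,(i) and \eqref{eq:unstable},
\begin{equation}\label{eq:sums}
\sum_am_a\vol(E_a)\leq C\theta m,\qquad\sum_am_a\int_{B_5}|Z_a|^p\leq Cm.
\end{equation}

\medskip\noindent\emph{(ii) A partition of unity.}
In this proof, a sheet over $y\in M$ is a triple $\alpha=(a,\gamma,z)$ with $z\in B_5$ and $\gamma\varphi_a(z)=y$. Its weight is $m_\alpha:=m_a$. Only indices with $d(y,q_a)<6$ occur, and there are at most $C$ of them. The first inequality in \eqref{eq:count}, with $r=6$, gives
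\begin{equation}\label{eq:mass}
\sum_{\alpha\text{ over }y}m_\alpha\leq C.
\end{equation}
Let $b(z):=\min\{1,\max\{0,5-|z|\}\}$ and
$$
S(y):=\sum_{(a,\gamma,z)\text{ over }y}m_a\,b(z).
$$
The function $S$ is $\Gamma$-invariant. Locally, it is a finite weighted sum of compositions of $b$ with local inverses of the maps $\gamma\varphi_a$. So it is locally Lipschitz, and $S+|\nabla S|\leq C$ almost everywhere by \eqref{eq:mass}. Every point of $\Omega$ lies in some $B(q_a,1)$, and $b=1$ on $B_4$. The second inequality in \eqref{eq:count}, with $r=1$, therefore gives $S\geq c_0$ on $\Omega$, for some $c_0=c_0(n)>0$. Define
$$
\beta_a(z):=\frac{b(z)}{\max\{c_0,S(\varphi_a(z))\}},\qquad z\in\overline B_5.
$$
These functions are $C$-Lipschitz, vanish on $\partial B_5$, and are at least $c$ on $B_4$.

For a sheet $\alpha=(a,\gamma,z)$ over $y$, write $\beta_\alpha:=\beta_a(z)$. Let $Z_\alpha,\nabla\beta_\alpha\in T_yM$ be the images of $Z_a(z)$ and $\nabla\beta_a(z)$ under $d(\gamma\varphi_a)_z$. We have $\sum_\alpha m_\alpha\beta_\alpha=\min\{1,S/c_0\}$, and the gradient of a Lipschitz function vanishes almost everywhere on each of its level sets. Thus
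\begin{equation}\label{eq:partition}
\sum_\alpha m_\alpha\beta_\alpha=1,\qquad\sum_\alpha m_\alpha\nabla\beta_\alpha=0\qquad\text{almost everywhere on }\Omega.
\end{equation}

\medskip\noindent\emph{(iii) The sum of the local inequalities.}
Consider
$$
I:=-\sum_am_a\int_{B_5}\ip{Z_a}{\nabla\beta_a}=-\int_Q\sum_\alpha m_\alpha\ip{Z_\alpha}{\nabla\beta_\alpha}\,d\mu.
$$
The sum converges absolutely by \eqref{eq:sums}, and the second equality is \eqref{eq:unfold}. Applying Proposition~\ref{prop:local}\,(ii) to $\beta_a/C$ in each stable chart, and using \eqref{eq:unstable}, we get
\begin{equation}\label{eq:lower}
I\geq c\lambda m-C\theta m.
\end{equation}
It remains to bound the second expression for $I$ from above.

\medskip\noindent\emph{(iv) The integral over $Q\setminus\Omega$.}
An index $a$ contributes only if $B(q_a,6)$ meets $Q\setminus\Omega$. In that case $B(q_a,1)\subseteq\partial_7\Omega$, and the contribution is at most $Cm_a\int_{B_5}|Z_a|\leq Cm_a$. By bounded overlap, the total is at most $C\mu(\partial_7\Omega)$.

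\medskip\noindent\emph{(v) The integral over $\Omega$.}
By \eqref{eq:partition}, almost everywhere on $\Omega$ we have
$$
\Big|\sum_\alpha m_\alpha\ip{Z_\alpha}{\nabla\beta_\alpha}\Big|
=\Big|\sum_{\alpha,\alpha'}m_\alpha m_{\alpha'}\beta_{\alpha'}\ip{Z_\alpha-Z_{\alpha'}}{\nabla\beta_\alpha}\Big|
\leq C\sum_{\alpha,\alpha'}m_\alpha m_{\alpha'}|Z_\alpha-Z_{\alpha'}|.
$$
Let $\nu$ be the measure $m_\alpha m_{\alpha'}\,d\mu(y)$ on the set of triples $(y,\alpha,\alpha')$, where $y$ runs through a fundamental domain and $\alpha,\alpha'$ are sheets over $y$. Call a sheet $(a,\gamma,z)$ exceptional if $z\in E_a$. Let $\mathcal E$ be the set of triples with at least one exceptional sheet. Summing over one of the two sheets by \eqref{eq:mass}, and then using \eqref{eq:unfold} and \eqref{eq:sums}, we find
$$
\int d\nu\leq Cm,\qquad\nu(\mathcal E)\leq C\theta m,\qquad\int(|Z_\alpha|^p+|Z_{\alpha'}|^p)\,d\nu\leq Cm.
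$$
Two sheets $(a,\gamma,z)$ and $(a',\gamma',z')$ over the same point are related by a transition $\tau$ with $\tau(z)=z'$ and $\gamma'\varphi_{a'}\circ\tau=\gamma\varphi_a$. Proposition~\ref{prop:local}\,(iii) thus gives $|Z_\alpha-Z_{\alpha'}|\leq\theta$ outside $\mathcal E$. Using H\"older's inequality on $\mathcal E$, we conclude that
$$
\int|Z_\alpha-Z_{\alpha'}|\,d\nu\leq C\theta m+C\theta^{1-1/p}m.
$$

\medskip
Combining \eqref{eq:lower} with Steps (iv) and (v) gives
$$
c\lambda m\leq C\theta^{1-1/p}m+C\mu(\partial_7\Omega),
$$
where $c$ and $C$ depend only on $n$. Fix $\theta$ with $C\theta^{1-1/p}\leq c\lambda/2$. Since $\mu(\Omega)\leq m<\infty$, the theorem follows.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

In this section we assume \eqref{eq:P} and $\mu(Q)<\infty$, and we write $\Theta(t):=\mu\{V\leq t\}$. The constant $A$ is the one in \eqref{eq:A}.

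\subsection{Proof of Theorem G}

\begin{prop}\label{prop:key}
Given $r\in(0,1)$, there is $\varepsilon=\varepsilon(n,\lambda,r)>0$ such that, for $t\leq\varepsilon$,
$$
\Theta(t)\leq K\Big(\Theta(At)-\Theta(t/A)+\mu\{\rho\leq r,\ V\leq At\}\Big),\qquad K:=\frac{C(n)}{\lambda r^2}.
$$
\end{prop}

\begin{proof}
Let $\Omega:=\{\rho>r/2,\ V\leq t\}$. The metric $(200/r)^2\g$ satisfies \eqref{eq:P} with $\lambda$ replaced by $\lambda(r/200)^2$. In this metric, each point of $\Omega$ is the image of the center of a chart of size $100$, and its unit ball has measure at most $(200/r)^nt$. For small $\varepsilon$, Theorem~\ref{thm:iso} therefore gives, in the original metric,
$$
\lambda r^2\mu(\Omega)\leq C\mu(\partial_{r/4}\Omega).
$$
Let $q\in\partial_{r/4}\Omega$. Then $V(q)\leq At$ by \eqref{eq:A}, and there is $q'\notin\Omega$ with $d(q,q')<r/4$. If $V(q')>t$, then $V(q)>t/A$. Otherwise $\rho(q')\leq r/2$, and then $\rho(q)\leq r$ by \eqref{eq:rho}. So $\mu(\partial_{r/4}\Omega)$ is at most the expression in parentheses. The claim follows because $\Theta(t)\leq\mu(\Omega)+\mu\{\rho\leq r,\ V\leq At\}$ and $\lambda r^2\leq n$.
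\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:G}]
Since $\Theta(t/A)\leq\Theta(t)$, Proposition~\ref{prop:key} yields
$$
\Theta(t/A)\leq\frac K{K+1}\big(\Theta(At)+\mu\{\rho\leq r\}\big)\qquad\text{for }t\leq\varepsilon.
$$
By induction on $j\geq0$,
$$
\Theta(A^{-2j}\varepsilon)\leq\Big(\frac K{K+1}\Big)^j\mu(Q)+K\mu\{\rho\leq r\}.
$$
As $\Theta$ is nondecreasing and bounded by $\mu(Q)$, this proves the theorem.
\end{proof}

\subsection{Proof of Theorem A}

\begin{lemma}\label{lem:sing}
If $M$ is $v_0$-noncollapsed after unwinding, then for all $q\in Q$ and $r\in(0,1)$,
$$
\mu\big(\{\rho\leq r\}\cap B(q,1/6)\big)\leq C(n,v_0)\,r^3\,\mu(B(q,1/6)).
$$
\end{lemma}

\begin{proof}
Choose an unwinding $\pi$ at a point over $q$ with $\vol B(\tilde x,1)\geq v_0$. By volume comparison, $\vol B(\tilde x,1/6)\geq cv_0$. So \eqref{eq:count} gives
$$
cv_0\leq\mathcal N(y,1/2)\,\mu(B(q,1/6))\qquad\text{for }y\in B(q,1/6).
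$$
Integrate this over $\{\rho\leq r\}\cap B(q,1/6)$. The composition of $\pi$ with a harmonic chart is a chart, so $\rho(\pi(z))\leq r$ implies $r_h(z)\leq r$. By \eqref{eq:unfold} and Theorem~\ref{thm:CN}, the integral of $\mathcal N(\cdot,1/2)$ over $\{\rho\leq r\}$ is therefore at most $C(n,v_0)r^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Cover $\{V\leq At\}$ with bounded overlap by balls of radius $1/6$ centered in this set. They are contained in $\{V\leq A^2t\}$. By Lemma~\ref{lem:sing},
$$
\mu\{\rho\leq r,\ V\leq At\}\leq C(n,v_0)\,r^3\,\Theta(A^2t).
$$
Since $K$ is of order $r^{-2}$, we can fix $r=r(n,\lambda,v_0)$ such that $K\,C(n,v_0)\,r^3\leq1/2$. For $t\leq\varepsilon$, Proposition~\ref{prop:key} now gives
$$
\Theta(t/A)\leq\Theta(t)\leq K\big(\Theta(A^2t)-\Theta(t/A)\big)+\tfrac12\Theta(A^2t).
$$
That is, $\Theta(t/A)\leq\vartheta\,\Theta(A^2t)$ with $\vartheta:=(2K+1)/(2K+2)<1$. Hence $\Theta(A^{-3j}\varepsilon)\leq\vartheta^j\mu(Q)$ for all $j\geq0$. The theorem follows, with $\delta$ defined by $A^{-3\delta}=\vartheta$.
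\end{proof}

\subsection{Proof of Theorem D}

We use Anderson's $\varepsilon$-regularity theorem, in the form that requires no lower volume bound; see \cite{And92} and \cite[Section~1]{CT06}. It is obtained by Moser iteration from $\Delta|\Rm|\geq-C|\Rm|^2$ and the volume-normalized Sobolev inequality.

\begin{theorem}\label{thm:anderson}
For $n\geq3$ there is $\varepsilon_n>0$ with the following property. If $\ric_\g=-\g$, $r\leq1$ and
$$
\frac{r^n}{\vol B(x,r)}\int_{B(x,r)}|\Rm|^{n/2}\leq\varepsilon_n,
$$
then $|\Rm|\leq Cr^{-2}$ on $B(x,r/2)$.
\end{theorem}

The conclusion implies $\rho(x)>c_1r$ for some $c_1=c_1(n)\in(0,1)$. Indeed, pull back the metric by $\exp_x$ to a ball of radius $cr$ in $T_xM$. The pulled-back metric has curvature at most $Cr^{-2}$ in norm, and injectivity radius at least $cr$ near the origin \cite{CGT82}. It therefore admits harmonic coordinates of size comparable to $r$ \cite{JK82}.

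\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $x\in M$ project to $q$, and let $r\leq1$. Lemma~\ref{lem:count} with $\pi=\id$ and volume comparison give
$$
\frac1{\vol B(x,r)}\int_{B(x,r)}|\Rm|^{n/2}\leq\frac C{\mu(B(q,r))}\int_{B(q,r)}|\Rm|^{n/2}\,d\mu.
$$
By Theorem~\ref{thm:anderson}, every $q$ with $\rho(q)\leq c_1r$ thus satisfies
$$
\mu(B(q,r))\leq Cr^n\int_{B(q,r)}|\Rm|^{n/2}\,d\mu.
$$
Summing over a maximal $r$-separated subset of $\{\rho\leq c_1r\}$, we get $\mu\{\rho\leq c_1r\}\leq C\Lambda r^n\mu(Q)$. Theorem~\ref{thm:G} at scale $c_1r$ then gives
$$
\Theta(t)\leq\big(C't^\delta+C(n)\Lambda r^{n-2}\big)\mu(Q),
$$
where $C'$ and $\delta$ depend only on $n$ and $r$. Since $n\geq3$, we can choose first $r$ and then $t$ so that each of the two terms is at most $\eta/2$. For $\eta=1/2$, some point has $V>t$, and hence $\mu(Q)>t$.
\end{proof}

\subsection{Consequences of non-collapsing}

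Corollaries~\ref{cor:B} and~\ref{cor:C} were derived in the Introduction. Two statements remain.

\begin{proof}[Proof of Corollary~\ref{cor:E}]
Scale so that $\ric_\g=-\g$. For an Einstein four-manifold, $\int_M|\Rm|^2$ is a fixed positive multiple of $\chi(M)$; see \cite[Chapter~6]{Bes87}. Since $|\Rm|\geq c$, this gives $\vol(M)\leq C\chi(M)$. We claim that also $\chi(M)\leq C\vol(M)$.

If $M$ is aspherical, this follows from a theorem of Sauer \cite{Sau09}: the $L^2$-Betti numbers of a closed aspherical $n$-manifold with $\ric\geq-(n-1)\g$ are at most $C(n)\vol(M)$. Their alternating sum is $\chi(M)$.

Otherwise, $M$ is diffeomorphic to the $k$-fold blow-up of a minimal surface $Y$ of general type. LeBrun's estimate \cite{LeB96,LeB99}, valid for every metric on $M$, gives
$$
16\vol(M)=\int_M\operatorname{scal}^2\geq32\pi^2c_1^2(Y).
$$
The Hitchin--Thorpe inequality gives $k\leq c_1^2(Y)$, and Noether's inequality gives $c_2(Y)\leq5c_1^2(Y)+36$. Hence $\chi(M)=c_2(Y)+k\leq42c_1^2(Y)$, and the claim follows.

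Theorem~\ref{thm:D} now applies to the finite group $\Gamma=\Isom(M)$, with an absolute constant $\Lambda$. It gives $|\Gamma|\leq C\vol(M)\leq C\chi(M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:F}]
For each $i$ and each integer $k\geq1$, choose a maximal $1$-separated subset of $\{V>1/k\}\subseteq M_i$. Its cardinality is bounded independently of $i$. By a diagonal argument, these points can be arranged into at most countably many sequences, each defined for large $i$, such that each sequence has a pointed limit and all mutual distances converge in $[0,\infty]$. The limits are noncollapsed. We may also assume that $\vol(M_i)$ converges.

Keep one sequence from each class of sequences at bounded distance, and call its limit $Y_l$. Balls of fixed radius about finitely many of the kept points are eventually disjoint. Volume convergence \cite{CC97} thus gives $\sum_l\mathcal H^n(Y_l)\leq\lim\vol(M_i)$.

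Conversely, fix $k$. For large $i$, the set $\{V>1/k\}$ is covered by balls of a fixed radius about a fixed finite number of the kept points. Hence
$$
\sum_l\mathcal H^n(Y_l)\geq\lim_i\vol(M_i)-\limsup_i\vol\{x\in M_i:V(x)\leq1/k\}.
$$
By Theorem~\ref{thm:A} or Theorem~\ref{thm:D}, the last term tends to zero as $k\to\infty$.
\end{proof}

\end{document}
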